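\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsthm,amsmath,amssymb,mathrsfs}
\usepackage[round]{natbib}
\usepackage{algorithm,algorithmic}
\usepackage[colorlinks,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\ep}{\epsilon}
\newcommand{\de}{\delta}
\newcommand{\X}{\mathscr X}
\newcommand{\Xb}{\overline{\mathscr X}}
\newcommand{\C}{\mathscr C}
\newcommand{\Hc}{\mathscr H}
\newcommand{\St}{\mathscr S}
\newcommand{\Li}{\mathscr L}
\newcommand{\Fam}{\mathscr F}
\newcommand{\Ph}{\hat P}
\newcommand{\E}{\mathbb E}
\newcommand{\GG}{\mathbb G}
\newcommand{\Rp}{R^{\mathrm{pop}}}
\DeclareMathOperator{\Ldim}{Ldim}
\DeclareMathOperator{\disc}{disc}
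\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator*{\avg}{avg}

\title{Differentially Private Empirical Processes:\\ Optimal Rates and a Donsker Dichotomy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
One Kolmogorov-Smirnov-type statistic can be made differentially private (DP) with noise of order $1/n$, but confidence bands, the bootstrap and repeated testing call for the whole empirical process. We determine when, and how accurately, this process can be released for an arbitrary class of sets in a possibly infinite sample space. If the class has infinite Littlestone dimension, it is known that no private estimator is uniformly consistent. We prove that in every other case privacy is asymptotically free: there is an $(\ep,\de)$-DP synthetic database whose empirical measure differs from that of the data by polynomially less than $n^{-1/2}$, so that it obeys Donsker's theorem with the non-private limit. More precisely, for each such class the minimax error is $\disc(\ep n)/(\ep n)$ up to powers of $\log(n/\de)$, where $\disc$ is the combinatorial discrepancy of the class. The best earlier bound for these classes was $(\ep n)^{-1/2}$ times logarithms. Our main tool is a \emph{private rounding} of the sample space to a finite set, under which no member of the class gains or loses more than polylogarithmically many records.
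\end{abstract}

\section{Introduction}

Much of nonparametric statistics rests on the empirical process $\sqrt n(\Ph-P)$, indexed by a class of sets $\C$. The Kolmogorov-Smirnov (KS) and Kuiper statistics are its suprema over half-lines and intervals. Confidence bands, minimum distance estimators and the bootstrap are justified by its convergence to a Brownian bridge. When the data are confidential, one would like to keep all of these methods.

Differential privacy (DP), due to \citet{dwork2006}, limits the influence that one record may have on the distribution of what is published. \citet{awan2022} showed that a single statistic of KS type is cheap to protect: it moves by at most $1/n$ when a record changes, so noise of order $1/(\ep n)$ suffices. Their argument applies to any class $\C$. However, a noisy statistic answers only one question. Each further null hypothesis uses more of the privacy budget, while a confidence band tests every null hypothesis at once. Moreover, for a general class the statistic is not distribution-free, and its critical value has to be estimated from the data too.

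We therefore ask for which classes the empirical measure itself can be published with uniform error $o(n^{-1/2})$, and what the smallest possible error is. There are two obstacles: 1) the general mechanisms that exploit the geometry of $\C$ need a finite sample space, and their error grows with its size, and 2) the general mechanisms for infinite sample spaces stop at error $n^{-1/2}$ times logarithms, which swamps the Brownian bridge.

We answer both questions for every class of sets. If $\C$ has finite Littlestone dimension, then the minimax uniform error of an $(\ep,\de)$-DP release is
\[
\frac{\disc_\C(\ep n)}{\ep n}\qquad\text{up to powers of }\log(n/\de),
\]
where $\disc_\C(s)$ is the largest discrepancy of $\C$ on $s$ points (Theorem \ref{thm:rate}). Neither the size of the sample space nor the number of sets appears, and the Littlestone dimension enters only through an additive term of order $1/(\ep n)$, up to logarithms. The discrepancy of such a class is polynomially smaller than $\sqrt s$, so we obtain a dichotomy (Theorem \ref{thm:donsker}). \emph{Either no private estimator is uniformly consistent over $\C$, or a private synthetic database satisfies the same Donsker theorem as the confidential data.} In the second case one release supports any number of KS-type tests, as well as a confidence band with the non-private asymptotic width.\\

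\noindent{\bf Organization: }Section \ref{s:background} fixes notation and collects the tools that we use. Section \ref{s:rounding} develops private rounding, which reduces an infinite sample space to a finite one and is the main new ingredient. Section \ref{s:rates} derives the minimax rate and evaluates it in examples. Section \ref{s:donsker} gives the dichotomy and its consequences for tests and bands, and Section \ref{s:discussion} discusses limitations. The proofs are in Appendix \ref{app:proofs} and the algorithms in Appendix \ref{app:alg}.\\

\noindent{\bf Related work: }\citet{smith2011} showed that privacy is asymptotically free for a broad family of finite-dimensional statistics. \citet{wasserman2010} studied private synthetic data in KS distance. Releasing an empirical measure uniformly over a class is known in computer science as query release or sanitization \citep{blum2013}. \citet{bun2015} proved it impossible for half-lines in an infinite ordered set. Building on \citet{alon2019} and \citet{bousquet2020}, \citet{ghazi2021} proved that it is possible exactly for classes of finite Littlestone dimension, with error of order $n^{-1/3}$ up to logarithms. \citet{li2025} improved this to $(\ep n)^{-1/2}$, up to logarithms and dimension factors. These are the closest results to ours. To our knowledge no $o(n^{-1/2})$ bound was known for general Littlestone classes.

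For finite sample spaces, \citet{muthukrishnan2012} proved lower bounds in terms of discrepancy, and our lower bound is an adaptation of theirs. \citet{nikolov2013} and \citet{nikolov2015} matched such bounds in mean squared error. For uniform error, \citet{nikolov2026} obtained a bound of order $\disc_\C(n)^{1/3}n^{-2/3}$ at fixed $\ep$. All of these upper bounds grow with the size of the sample space.

Our proofs borrow several ideas. Irreducible classes are due to \citet{ghazi2021}, and we use them in the form given by \citet{lyu2025}. The strata of Lemma \ref{lem:strata} are a variant of the data-independent rank of \citet{moran2026}, who prove sharper counting bounds and use them to select one hypothesis privately. Partitioning a set into nearly homogeneous pieces by induction on Littlestone dimension goes back to \citet{malliaris2014}. Charging a record only for the steps that affect it appears in \citet{gupta2010}, \citet{kaplan2021}, \citet{feldman2021} and \citet{cohen2023}, and was applied to query release on finite spaces by \citet{ghazi2025}. What is new in Section \ref{s:rounding} is a way to make polynomially many selections from an infinite class at a polylogarithmic privacy cost, and to arrange that they settle the position of every point of the space.

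\section{Notation and background}\label{s:background}

Let $\X$ be a set and let $\C$ be a class of subsets of $\X$, at least one of which differs from $\emptyset$ and $\X$. We identify sets with their indicator functions. A database $x\in\X^n$ has empirical measure $\Ph_x(c)=n^{-1}\sum_i c(x_i)$. For real functions $P,Q$ on $\C$, put $\|P-Q\|_\C=\sup_{c\in\C}|P(c)-Q(c)|$. The letter $K$ denotes an absolute constant that may change from line to line.

Statements about fixed databases hold for arbitrary $\X$. When the data are random we take $\X$ to be countable, for example all finite strings or $\mathbb Q^p$. Suprema over $\C$ can then be restricted to a countable subclass, so no measurability questions arise.

\subsection{Classes of sets}

For $\Hc\subset\{0,1\}^U$, $g\in\{0,1\}^U$ and $A\subset U$, write $\Hc[g,A]=\{h\in\Hc: h=g\text{ on }A\}$. A \emph{cylinder} is a subset of $\{0,1\}^U$ obtained by fixing finitely many coordinates.

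\begin{definition}[Littlestone dimension]
Set $\Ldim\emptyset=-1$, and $\Ldim\Hc\ge0$ if $\Hc$ is nonempty. Recursively, $\Ldim\Hc\ge r+1$ if for some $u\in U$ both $\{h\in\Hc:h(u)=0\}$ and $\{h\in\Hc:h(u)=1\}$ have dimension at least $r$.
\end{definition}

Two facts follow at once for a class of finite dimension $r\ge0$:
\begin{itemize}
\item[(L1)] for each $u$, at most one of the two subclasses above has dimension $r$;
\item[(L2)] some subclass with at most $2^r$ members has dimension $r$.
\end{itemize}
The \emph{dual} of $\C$ is the class of functions $c\mapsto c(x)$, $x\in\X$. It has finite Littlestone dimension whenever $\C$ does \citep{bhaskar2021}. For such a class we put
\[
d=\max\{2,\ \Ldim\C,\ \Ldim(\text{dual of }\C)\},\qquad v=\max\{2,\ \mathrm{VC}(\C),\ \mathrm{VC}(\text{dual of }\C)\},
\]
so that $v\le d$. By Sauer's lemma, $\C$ has at most $(s+1)^v$ traces on any $s$ points.

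\begin{definition}[Discrepancy]
For an integer $s\geq1$,
\[
\disc_\C(s)=\max_{S\subset\X,\ |S|\le s}\ \ \min_{\chi:S\to\{-1,1\}}\ \ \max_{c\in\C}\ \Big|\sum_{y\in S\cap c}\chi(y)\Big|.
\]
\end{definition}

We use three classical results.
\begin{itemize}
\item[(D1)] For $j\le s$, every $j\times j$ submatrix of $(c(x))_{c\in\C,x\in\X}$ has determinant at most $(2\disc_\C(s))^j$ in absolute value \citep{lovasz1986}.
\item[(D2)] If $\C$ has $O(s^\nu)$ traces on $s$ points, where $\nu>1$, then $\disc_\C(s)=O(s^{1/2-1/(2\nu)})$ \citep{matousek1995}.
\item[(D3)] If a class has VC dimension at most $v$, and its members satisfy $\mu(c\triangle c')\ge\eta$ pairwise for a probability measure $\mu$ and some $\eta\in(0,1]$, then the logarithm of its size is at most $Kv\log(e/\eta)$ \citep{haussler1995}.
\end{itemize}

\subsection{Differential privacy}

Two databases are \emph{adjacent} if they differ in one entry.

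\begin{definition}[Differential privacy]
A mechanism $M$ is $(\ep,\de)$-DP if $\Pr(M(x)\in E)\le e^\ep\Pr(M(x')\in E)+\de$ for all adjacent $x,x'$ and all events $E$.
\end{definition}

Throughout, $0<\ep\le1$, $0<\de<1$ and $\ell=\log(en/\de)$. Privacy is preserved by post-processing, and the parameters add under adaptive composition. A vector statistic with Euclidean sensitivity $D$ becomes $(\ep,\de)$-DP, for $\ep<1$, after adding independent $N(0,2D^2\log(2/\de)/\ep^2)$ noise to each coordinate \citep{dwork2014}. If $\omega$ is drawn from $m$ candidates with probability proportional to $e^{\beta\phi(\omega)}$, then
\begin{equation}\label{eq:gibbs}
\E\,\phi(\omega)\ge\max\phi-\beta^{-1}\log m,
\end{equation}
because the entropy of $\omega$ is at most $\log m$.

We study the minimax errors for the empirical measure and for the population,
\[
R_n=\inf_M\sup_{x\in\X^n}\E\|M(x)-\Ph_x\|_\C,\qquad
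\Rp_n=\inf_M\sup_P\ \E_{x\sim P^n}\|M(x)-P\|_\C .
\]
Here $M$ ranges over $(\ep,\de)$-DP mechanisms whose output is a real function on $\C$.

Our mechanisms make many random draws, and each record matters for few of them. The next lemma is a convenient form of individual privacy accounting. Put $\kappa(\ep,\de)=\ep/(4\log(e/\de))$.

\begin{lemma}\label{lem:account}
Consider two procedures that make a bounded number of successive draws from finite sets. Suppose that after any history either both stop, or they draw from laws $p$ and $p'$ with $p'(\omega)\propto p(\omega)e^{u(\omega)}$, where $p$ and $u$ may depend on the history. If $\sum_tu_t(\omega_t)^2\le\kappa(\ep,\de)^2$ along every possible transcript, then the laws of the two transcripts satisfy $\mathsf P'(E)\le e^\ep\mathsf P(E)+\de$ for all $E$.
\end{lemma}

\section{Private rounding of Littlestone classes}\label{s:rounding}

In this section $\C$ has finite Littlestone dimension. We construct a public map $\pi$, defined on all of $\X$ and taking finitely many values, such that replacing each record $x_i$ by $\pi(x_i)$ hardly changes any count.

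\subsection{Irreducible classes and strata}

\begin{definition}[Irreducibility: \citealp{ghazi2021}]
Let $k\ge1$. A nonempty class $\Hc\subset\{0,1\}^U$ of finite dimension is \emph{$k$-irreducible} if there is $\sigma\in\{0,1\}^U$, called its \emph{center}, such that $\Ldim\Hc[\sigma,A]=\Ldim\Hc$ whenever $|A|\le k$.
\end{definition}

\begin{lemma}[\citealp{ghazi2021,lyu2025}]\label{lem:split}
If a nonempty class $\Hc$ of finite dimension is not $k$-irreducible, then $\{0,1\}^U$ can be partitioned into at most $k+1$ cylinders, each fixing at most $k$ coordinates and meeting $\Hc$ in a class of smaller dimension.
\end{lemma}

Given $\Hc$ with $\Ldim\Hc\le d$ and an integer $k\geq1$, put $k_r=2^{d-r}(k+1)$ and define the \emph{strata}
\[
\St_r=\big\{g\in\{0,1\}^U:\ \Ldim\Hc[g,A]\ge r\text{ whenever }|A|\le k_r\big\},\qquad r=0,\dots,d.
\]
Then $\Hc\subset\St_0$, and every member of a stratum agrees with some member of $\Hc$ on any $k$ given points. The strata do not depend on the data. They may be infinite, but each of them is locally finite away from the higher ones.

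\begin{lemma}\label{lem:strata}
Let $V$ be a cylinder fixing at most $k$ coordinates. If $V\cap\St_j=\emptyset$ for all $j>r$, then $|V\cap\St_r|\le(2^d(k+1))^d$.
\end{lemma}

\subsection{Cells and centers}

From now on $k=2^{d+1}n$. We round to ideal points, which no $k$ members of $\C$ can distinguish from real ones. Let $\Xb$ be the set of functions $y:\C\to\{0,1\}$ that agree, on any $k$ members of $\C$, with $c\mapsto c(x)$ for some $x\in\X$. We write $c(y)$ for $y(c)$ and regard each point of $\X$ as an element of $\Xb$. In this way $\C$ becomes a class on $\Xb$.

For $B\subset\X$, let $\rank B$ be the Littlestone dimension of the class $\{c\mapsto c(x):x\in B\}$, which is at most $d$. Call a nonempty set $A\subset\X$ a \emph{cell} if the corresponding class is $k$-irreducible, and let $\sigma_A$ be its center. The center lies in $\Xb$, since a class of nonnegative dimension is nonempty.

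\begin{lemma}\label{lem:cells}
\begin{enumerate}
\item As a class on $\Xb$, $\C$ has Littlestone dimension at most $d$, has VC and dual VC dimensions at most $v$, and satisfies the determinant bound (D1) for every $s\le n$, with the original $\disc_\C$.
\item Every subset of $\X$ can be partitioned into at most $(k+1)^d$ cells.
\item Let $A$ be a cell, and let $g$ lie in one of the strata of $\C$ on $\Xb$. Then
\[\rank\{x\in A:g(x)\ne g(\sigma_A)\}<\rank A.\]
\end{enumerate}
\end{lemma}

\subsection{The rounding mechanism}

Suppose that $\X$ is partitioned into cells, and that each point is tentatively rounded to the center of its cell. Algorithm \ref{alg:round} searches for a function $g$ on which the rounding is wrong for many records. It publishes $g$ and sets aside all points of $\X$ on which $g$ is wrong. This is repeated until no such function is left, and the rounding is then made final for the remaining points. By part 3 of Lemma \ref{lem:cells}, the points set aside fall into groups of smaller rank. After $d+1$ such epochs nothing remains.

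An epoch may publish as many as $n$ functions, but each record is set aside at most once in it, and Lemma \ref{lem:account} charges only for that draw. The search goes through the strata from the top down. Once the higher strata have been cleared, Lemma \ref{lem:strata} shows that the current one has a short list of offenders, so the sparse sampling method of \citet{ghazi2020} applies.

\begin{theorem}[Private rounding]\label{thm:round}
Let $\C$ have finite Littlestone dimension. Algorithm \ref{alg:round} is $(\ep,\de)$-DP. For every $x\in\X^n$ it outputs a map $\pi:\X\to\Xb$ with $\log|\pi(\X)|\le Kd^3\log(en)$ and
\[
\E\,\sup_{c\in\C}\ \#\{i:c(x_i)\ne c(\pi(x_i))\}\le\frac{Kd^5\ell^2}{\ep}.
\]
\end{theorem}

\begin{remark}
Since $\pi$ is public, any DP mechanism for a finite sample space can afterwards be run on $(\pi(x_1),\dots,\pi(x_n))$. Theorem \ref{thm:round} thus carries such mechanisms over to all Littlestone classes. The additive loss is $1/(\ep n)$ up to logarithms, which is the cost of a single noisy KS statistic.
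\end{remark}

\section{Minimax rates}\label{s:rates}

\subsection{Methodology}

After rounding, the logarithm of the size of the sample space is polynomial in $d$. A second reduction, based on iterative reweighting \citep{bronnimann1995}, lets us replace $d$ by $v$. In the next three statements, $Y$ is a set of $N$ points and $\Hc$ is a class of $m$ subsets of $Y$. We put $J=1+\lfloor\log_2N\rfloor$ and $G=1+\lfloor\log_2m\rfloor$, and we write $h$ for the histogram of a database in $Y^n$.

\begin{lemma}\label{lem:net}
Suppose that $\Hc$ has VC dimension at most $v$. Algorithm \ref{alg:net} is $(\ep,\de)$-DP. It outputs a subclass $\Hc_0$ with $\log|\Hc_0|\le Kv\log(enJ)$ and a map $\rho:\Hc\to\Hc_0$ such that
\[
\E\max_{c\in\Hc}h(c\triangle\rho(c))\le KG\sqrt J\log(e/\de)/\ep .
\]
\end{lemma}

It remains to release the counts on a finite space. We know of no published bound in the uniform norm that is sharp enough, so we prove what we need. As in \citet{nikolov2013}, we split the incidence matrix into a part suited to Gaussian noise and a small residual.

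\begin{lemma}\label{lem:spectral}
Let $s\ge1$ and $\Delta\ge1$. Suppose that for all $j\le s$, every $j\times j$ submatrix of $(c(y))_{c\in\Hc,y\in Y}$ has determinant at most $\Delta^j$ in absolute value. Put $\Gamma=e\Delta(1+\log s)$. Then for each nonempty $Z\subset Y$ there are Euclidean vectors $a_c$ $(c\in\Hc)$ and $b_y$ $(y\in Z)$ such that, with $r_c(y)=c(y)-\langle a_c,b_y\rangle$,
\[
\max_c\|a_c\|^2\le4\Gamma,\qquad\avg_{y\in Z}\|b_y\|^2\le G\Gamma,\qquad\max_c\ \avg_{y\in Z}r_c(y)^2\le\frac{4e\Delta^2}{s}.
\]
\end{lemma}

We handle the residual by private multiplicative weights \citep{hardt2012}, with the product update of \citet{cesa2007}. Points at which the residuals are too large are postponed to a later stage, in the spirit of \citet{ghazi2025}.

\begin{proposition}\label{prop:finite}
Under the assumptions of Lemma \ref{lem:spectral}, with $s\le n$, Algorithm \ref{alg:finite} is $(\ep,\de)$-DP and its output satisfies
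\[
\E\max_{c\in\Hc}|\tilde h(c)-h(c)|\le K\Delta\log(en)\sqrt G\,J\left(\frac ns\log(enN)+\frac{GJ\log(eJ/\de)}{\ep}\right).
\]
\end{proposition}

Combining the three mechanisms gives the upper bound in the following theorem.

\begin{theorem}[Minimax rate]\label{thm:rate}
Let $\C$ have finite Littlestone dimension. Let $\de\le\ep/10$, $n\ge1/\ep$ and $s=\lfloor\ep n\rfloor$. Then
\begin{equation}\label{eq:rate}
\frac{\disc_\C(s)}{1300\,\ep n\log(en)}\ \le\ R_n\ \le\ K\,\frac{v^6\ell^6\disc_\C(s)+d^6\ell^3}{\ep n}.
\end{equation}
The upper bound is attained by a mechanism that outputs $\Ph_z$ for a synthetic database $z\in\X^n$. If $\X$ is countable, then $\Rp_n$ is at least the larger of $K^{-1}n^{-1/2}$ and the left side of \eqref{eq:rate}, and at most $K\sqrt{v/n}$ plus the right side.
\end{theorem}

\subsection{Examples}

Classes of finite Littlestone dimension include the zero sets of polynomials of bounded degree in a fixed number of variables, over any field. They include the cells and margins of a contingency table with a fixed number of nominal attributes, even if the set of possible categories is infinite. They are also closed under Boolean combinations of a bounded number of sets \citep{alon2020}. Finally, any VC class on records of $b$ bits has $d\le v(b+1)$, so the precision $b$ affects only the additive term in \eqref{eq:rate}.

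\begin{corollary}\label{cor:shatter}
Let $\ep,\de,n$ be as in Theorem \ref{thm:rate}. If $\C$ has finite Littlestone dimension and $O(s^\nu)$ traces on $s$ points, where $\nu>1$, then
\[
R_n=O\big(\ell^6(\ep n)^{-\frac12-\frac1{2\nu}}\big),
\]
with a constant depending only on $\C$ and $\nu$. For each integer $\nu\ge2$ there is such a class on a countable set for which both $R_n$ and $\Rp_n$ are $\Omega\big((\ep n)^{-\frac12-\frac1{2\nu}}/\log(en)\big)$.
\end{corollary}

So the number of records needed for empirical accuracy $\alpha$ is $\ep^{-1}\alpha^{-2\nu/(\nu+1)}$ up to logarithms, in place of the $\ep^{-1}\alpha^{-2}$ of \citet{li2025}.

\begin{remark}
The rate is not a function of the dimensions or of $\nu$. For lines in the plane over the algebraic closure of $\mathbb F_2$, the proof of Corollary \ref{cor:shatter} gives $R_n=(\ep n)^{-3/4}$ up to logarithms. For lines in $\mathbb R^2$, the worst-case discrepancy of $s$ points and $s$ lines is $s^{1/6}$ up to logarithms \citep{chazelle2001}. Our upper bound uses discrepancy only through (D1), which involves at most $s$ sets at a time. Hence in this case $R_n=(\ep n)^{-5/6}$ up to logarithms.
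\end{remark}

\section{A private Donsker theorem}\label{s:donsker}

In this section $\X$ is countable and $\ep\in(0,1]$ is fixed. We assume $\de=\de_n=o(n^{-2})$ and $\log(1/\de_n)=n^{o(1)}$, as holds for $\de_n=n^{-3}$ or $\de_n=n^{-\log n}$. Let $\GG_P$ be the $P$-Brownian bridge on $\C$, with covariance $P(c\cap c')-P(c)P(c')$.

\subsection{The dichotomy}

\begin{theorem}[Donsker dichotomy]\label{thm:donsker}
\begin{enumerate}
\item If $\Ldim\C=\infty$, then $\Rp_n\ge1/8$ for all large $n$.
\item If $\Ldim\C<\infty$, then there are $(\ep,\de_n)$-DP mechanisms $x\mapsto z\in\X^n$ with
\[
\sup_{x\in\X^n}\ \sqrt n\ \E\|\Ph_z-\Ph_x\|_\C\le n^{-\frac1{2v}+o(1)}.
\]
In particular, if $x\sim P^n$ then $\sqrt n(\Ph_z-P)$ converges weakly to $\GG_P$ in $\ell^\infty(\C)$, for every $P$.
\end{enumerate}
\end{theorem}

Part 1 is known \citep{bun2015,alon2019,ghazi2021}, and we include the short deduction for completeness. Part 2 shows that there is nothing between the two extremes. No class of sets is privately estimable only at a slower rate than $n^{-1/2}$, or only with an inflated limiting variance.

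\begin{remark}
The budget may also shrink with $n$. By Corollary \ref{cor:shatter}, the Donsker theorem persists when $\ep_n\ge n^{-1/(\nu+1)+\eta}$ for some $\eta>0$. The lower bound there shows that the exponent $1/(\nu+1)$ cannot be improved for integer $\nu$, if the error is to be $O(n^{-1/2})$ uniformly in $P$.
\end{remark}

\begin{remark}
The relaxation $\de>0$ is needed. An infinite class admits infinitely many point masses at mutual distance $1$. The events that the output is at distance less than $1/2$ from one of them are disjoint. Under $(\ep,0)$-DP the probability of each event changes by at most a factor $e^{\ep n}$ between any two databases, so these probabilities cannot be bounded away from zero on the corresponding constant databases. Hence $\Rp_n\ge1/2$ for every infinite class.
\end{remark}

\subsection{Tests and confidence bands}

For a nonempty family $\Fam$ of distributions, let $T_\Fam(x)=\inf_{Q\in\Fam}\|\Ph_x-Q\|_\C$. This is the analogue for $\C$ of the goodness-of-fit statistic of \citet{awan2022}.

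\begin{corollary}\label{cor:band}
Let $\Ldim\C<\infty$, and let $z$ be the synthetic database of Theorem \ref{thm:donsker} for the class $\{c\cap c':c,c'\in\C\}$.
\begin{enumerate}
\item $\sup_x\sqrt n\,\E\sup_\Fam|T_\Fam(z)-T_\Fam(x)|\to0$, where the inner supremum is over all families.
\item Let $x\sim P^n$, where $0<P(c)<1$ for some $c\in\C$, and let $0<\alpha<1$. Let $\hat t$ be the $(1-\alpha)$-quantile of $\sqrt n\|\Ph_{z^*}-\Ph_z\|_\C$, where $z^*$ is a bootstrap resample of $z$. Then $\hat t$ converges in probability to the $(1-\alpha)$-quantile of $\|\GG_P\|_\C$, and
\[
\Pr\big(|\Ph_z(c)-P(c)|\le\hat t/\sqrt n\ \text{ for all }c\in\C\big)\to1-\alpha .
\]
\end{enumerate}
\end{corollary}

One may now reject $H_0:P\in\Fam$ whenever $\sqrt n\,T_\Fam(z)>\hat t$. No true hypothesis is rejected if the band covers $P$. The familywise error is therefore asymptotically at most $\alpha$, however many hypotheses are tested and even if they are chosen after seeing $z$. None of these tests uses any further privacy budget. Part 1 is uniform in $x$, so the private and non-private statistics also have the same limits under any sequence of local alternatives.

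\section{Discussion}\label{s:discussion}

We have shown that two combinatorial quantities govern the private release of an empirical process indexed by sets. The Littlestone dimension decides whether release is possible. When it is, the discrepancy gives the error up to logarithms, and this error is negligible next to sampling error.

Half-lines in $\mathbb Q$ or $\mathbb R$ have infinite Littlestone dimension. The classical KS statistic is thus on the negative side of the dichotomy: each hypothesis can be tested privately, but the tests cannot be inverted into a uniformly shrinking private band. For half-lines on a finite grid our general bound applies, although the specialized mechanisms of \citet{bun2015} depend far more mildly on the size of the grid.

Our results are about statistical possibility. The mechanisms search over infinite classes, and we make no claim that they are computationally efficient. We have not optimized the powers of $v$, $d$ and $\ell$, and the exact logarithmic factors remain open. The rounding argument also relies on the functions being binary, so the corresponding questions for classes of real-valued functions need other ideas.

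\appendix

\section{Proofs}\label{app:proofs}

\begin{proof}[Proof of Lemma \ref{lem:account}]
Let $\alpha=1/(2\kappa)=2\log(e/\de)/\ep$. Every possible outcome extends to a transcript, so $|\alpha u(\omega)|\le1/2$. We have $e^{t-t^2}\le1+t$ for $|t|\le1/2$. Together with Jensen's inequality, this gives at every history
\[
\E_p\big[(p'/p)^\alpha e^{-\alpha^2u^2}\big]=\frac{\E_pe^{\alpha u-\alpha^2u^2}}{(\E_pe^u)^\alpha}\le\frac{1+\alpha\E_pu}{e^{\alpha\E_pu}}\le1 .
\]
Let $\xi=\mathsf P'/\mathsf P$ be the likelihood ratio of the transcript. Iterating the last display gives $\E_{\mathsf P}[\xi^\alpha\exp(-\alpha^2\sum_tu_t^2)]\le1$, and so $\E_{\mathsf P}\xi^\alpha\le e^{1/4}$. Therefore
\[
\mathsf P'(\xi>e^\ep)\le e^{-(\alpha-1)\ep}\,\E_{\mathsf P}\xi^\alpha\le e^{1/4+\ep-2\log(e/\de)}\le\de .
\]
Finally, $\mathsf P'(E)\le e^\ep\mathsf P(E)+\mathsf P'(\xi>e^\ep)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:split}]
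By (L1) we can choose $\sigma$ so that, for each $u$, the class $\{h\in\Hc:h(u)\ne\sigma(u)\}$ has smaller dimension than $\Hc$. Since $\sigma$ is not a center, there are $u_1,\dots,u_j$ with $j\le k$ such that $\Hc[\sigma,\{u_1,\dots,u_j\}]$ also has smaller dimension. Partition $\{0,1\}^U$ according to the first $i$ at which a function differs from $\sigma$ at $u_i$, with one more part for the functions that differ at none of them.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:strata}]
We show by downward induction on $j=d,\dots,r$ that $V$ can be partitioned into at most $\prod_{i=j+1}^d(k_i+1)$ cylinders $W$, each fixing at most $k_j-1$ coordinates and satisfying $\Ldim(\Hc\cap W)\le j$. For $j=d$ take $W=V$.

Let $j>r$, and let $W$ be a part with $\Ldim(\Hc\cap W)=j$. Suppose that $\Hc\cap W$ is $k_j$-irreducible with center $\sigma$. Then $\sigma\in\St_j$. Also $\sigma\in W$, because at each coordinate $\sigma$ agrees with some member of $\Hc\cap W$. This contradicts $V\cap\St_j=\emptyset$. So Lemma \ref{lem:split} splits $W$ into at most $k_j+1$ cylinders on which the dimension is at most $j-1$. Each of them fixes at most $2k_j-1=k_{j-1}-1$ coordinates. Parts whose dimension is already below $j$ are left as they are. This completes the induction.

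Now let $W$ be a part at level $j=r$, and let $g\in W\cap\St_r$. For any $u$, the class $\{h\in\Hc\cap W:h(u)=g(u)\}$ has the form $\Hc[g,A]$ with $|A|\le k_r$, so its dimension is at least $r$. Since $\Ldim(\Hc\cap W)\le r$, fact (L1) shows that $g(u)$ is determined by $W$. Each part therefore contains at most one member of $\St_r$. There are at most $(k_1+1)^d\le k_0^d$ parts.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:cells}]
\begin{enumerate}
\item On any $k$ members of $\C$, each point of $\Xb$ behaves like a point of $\X$. A violation of the Littlestone or VC bound is witnessed by at most $2^{d+1}\le k$ members of $\C$, using (L2). A violation of the dual VC bound is witnessed by $v+1\le k$ members, and a violation of (D1) by at most $n\le k$ members. Each violation would therefore also occur in $\X$.
\item A set of rank $0$ corresponds to a single function and is a cell. By Lemma \ref{lem:split}, a nonempty set that is not a cell splits into at most $k+1$ sets of smaller rank. Induct on the rank.
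\item Suppose that the set in question has the same rank as $A$. By (L2) it has a subset $B$ of this rank with at most $2^d$ points. Since $2^d+1\le k$, some $c\in\C$ agrees with $g$ on $B\cup\{\sigma_A\}$. Then $\{x\in A:c(x)\ne c(\sigma_A)\}$ contains $B$, so it has the rank of $A$. By irreducibility, $\{x\in A:c(x)=c(\sigma_A)\}$ has the rank of $A$ as well. This contradicts (L1).\qedhere
\end{enumerate}
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:round}]
We use the notation of Algorithm \ref{alg:round}. Its state and its output are functions of the transcript of draws, with an abort recorded in the transcript.

\emph{Termination and range.} Each draw other than $\bot$ has positive score, so it removes at least one record from $W$. An epoch thus has at most $n$ such draws, and there are at most $T$ draws in all. By part 3 of Lemma \ref{lem:cells}, each group formed at the end of an epoch has smaller rank than the cell it came from. So all cells in epoch $j$ have rank at most $d-j$, and $Z$ is empty after epoch $d$. Hence $\pi$ is defined on all of $\X$. There are at most $(k+1)^d$ cells at the start, and each epoch multiplies their number by at most $n(k+1)^d$. This gives $|\pi(\X)|\le(d+1)(n(k+1)^d)^{d+1}$, whose logarithm is at most $Kd^3\log(en)$.

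\emph{Accuracy.} Call a draw at level $r$ \emph{bad} if it equals $\bot$ although some $g\in\St_r$ has $f(g)>\theta_r$. Such a $g$ is in the list, and its weight exceeds $e^{\beta\lambda}$ times that of $\bot$. The probability that some draw is bad is therefore at most $Te^{-\beta\lambda}$.

We claim that the algorithm cannot abort before a bad draw has occurred. Suppose that it is at level $r$ and that no draw has been bad. Scores do not increase within an epoch, so
\begin{equation}\label{eq:invariant}
f(g)\le\theta_j\le\theta_{r+1}\qquad\text{for all }j>r\text{ and }g\in\St_j .
\end{equation}
The score of a function depends only on its restriction to $S=\{x_i,\tau(x_i):x_i\in Z\}\subset\Xb$, and $|S|\le2n\le k$. The restriction of a member of $\St_r$ to $S$ is a trace of $\C$, so there are at most $(2n+1)^d$ such restrictions. Each of them defines a cylinder on which $f$ is constant. If this constant exceeds $\theta_{r+1}$, then the cylinder misses all higher strata by \eqref{eq:invariant}. By Lemma \ref{lem:strata} it then contains at most $(2^d(k+1))^d$ members of $\St_r$. Hence $|\Li|\le\Lambda$, as claimed.

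If no draw is bad, then at the end of each epoch every $c\in\C\subset\St_0$ has $f(c)\le\theta_0$. At that moment $f(c)$ is the number of records settled in this epoch with $c(x_i)\ne c(\pi(x_i))$. Summing over the epochs,
\[
\E\sup_c\#\{i:c(x_i)\ne c(\pi(x_i))\}\le(d+1)\theta_0+nTe^{-\beta\lambda}\le2(d+1)^2\lambda+1 .
\]
We have $\beta^{-1}\le K\sqrt d\,\ell/\ep$ and $\log(40nT\Lambda/\de)\le Kd^2\ell$, which gives the stated bound.

\emph{Privacy.} Fix adjacent $x,x'$, differing in entry $i$, and let $\mathsf P,\mathsf P'$ be the laws of their transcripts. After a given history, let $f,f'$ be their scores and $\Li,\Li'$ their lists. Note that $|f-f'|\le1$. Define auxiliary procedures, with laws $\mathsf Q$ and $\mathsf Q'$, by running the algorithm on $x$ and on $x'$ but with the common list $\Li\cap\Li'$. Both abort when this list has more than $\Lambda$ members, and both make at most $T$ draws.

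The auxiliary procedures have the form required by Lemma \ref{lem:account}, with $u(g)=\beta(f'(g)-f(g))$ and $u(\bot)=0$. We have $|u|\le\beta$. Moreover $u(\omega)\ne0$ only if the draw $\omega$ removes $x_i$ or $x_i'$ from $W$, and this happens at most twice per epoch. So $\sum_tu_t^2\le2(d+1)\beta^2=\kappa(\ep,\de/2)^2$, and
\begin{equation}\label{eq:aux}
\mathsf Q'(E)\le e^\ep\mathsf Q(E)+\de/2\qquad\text{for all }E.
\end{equation}

We next compare $\mathsf P$ with $\mathsf Q$. At a history where the algorithm on $x$ does not abort, $|\Li\cap\Li'|\le|\Li|\le\Lambda$, so the auxiliary procedure does not abort either. Its next draw is the true draw conditioned to avoid $\Li\setminus\Li'$. A member $g$ of $\Li\setminus\Li'$ has $f(g)\le f'(g)+1\le\theta_{r+1}+1$. Comparing its weight with that of $\bot$, we see that $\Li\setminus\Li'$ has probability at most $\Lambda e^{\beta}e^{-\beta\lambda}$. Couple the two procedures draw by draw, and add the probability that the true algorithm aborts. This bounds the total variation distance between $\mathsf P$ and $\mathsf Q$ by
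\[
T(1+\Lambda e^\beta)e^{-\beta\lambda}\le4T\Lambda e^{-\beta\lambda}\le\de/10 .
\]
The same bound holds for $\mathsf P'$ and $\mathsf Q'$. With \eqref{eq:aux}, we obtain
\[\mathsf P'(E)\le e^\ep\mathsf P(E)+\de/2+(1+e)\de/10\le e^\ep\mathsf P(E)+\de.\qedhere\]
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:net}]
The weight of a point starts at $1/N$ and is doubled only while it is below $1$. So each point lies in at most $J$ of the chosen sets. The lists $\Li_t$ depend only on earlier draws. If a record $y$ is replaced by $y'$, then Lemma \ref{lem:account} applies with $u(B)=\beta(B(y')-B(y))$, and $\sum_tu_t^2\le2J\beta^2=\kappa(\ep,\de)^2$. This proves privacy.

For the same reason, $\sum_{t\le T}h(B_t)\le nJ=T$. The lists decrease with $t$, contain the empty set, and have at most $m^2$ members. Let $\Li_{T+1}$ be the list for the final weights. By \eqref{eq:gibbs},
\[
\E\max_{B\in\Li_{T+1}}h(B)\le\frac1T\sum_{t\le T}\E\max_{B\in\Li_t}h(B)\le1+\frac{2\log m}{\beta}.
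\]
Every set $c\triangle\rho(c)$ belongs to $\Li_{T+1}$, which gives the error bound. Each round adds less than $1$ to the total weight, so the final total is at most $1+T$. Now apply (D3) to the normalized weights, with $\eta=1/(1+T)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:spectral}]
Fix a nonempty $I\subset\Hc$. Let $A$ be the matrix $(c(y))_{c\in I,y\in Z}$ divided by $\sqrt{|I||Z|}$. Write its singular value decomposition as $\sum_j\sigma_jp_jq_j^\top$, with $\sigma_1\ge\sigma_2\ge\cdots$ padded by zeros. Let $e_j$ be the $j$th elementary symmetric polynomial in the numbers $\sigma_i^2$. By the Cauchy-Binet formula, $e_j$ is the sum of the squared $j\times j$ minors of $A$. So for $j\le s$,
\[
e_j\le\binom{|I|}{j}\binom{|Z|}{j}\frac{\Delta^{2j}}{(|I||Z|)^j}\le\frac{\Delta^{2j}}{(j!)^2}.
\]
Since $\sigma_j^{2j}\le e_j$ and $j!\ge(j/e)^j$, we get $\sigma_j\le e\Delta/j$, and hence $\sum_{j<s}\sigma_j\le\Gamma$.

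Next, $s!\,e_s$ is the sum of $\sigma_{i_1}^2\cdots\sigma_{i_s}^2$ over ordered tuples of distinct indices. Whichever $s-1$ indices are excluded, the remaining $\sigma_i^2$ sum to at least $\sum_{j\ge s}\sigma_j^2$. Therefore
\[
\Big(\sum_{j\ge s}\sigma_j^2\Big)^s\le s!\,e_s\le\frac{\Delta^{2s}}{s!},\qquad\text{so}\qquad\sum_{j\ge s}\sigma_j^2\le\frac{e\Delta^2}{s}.
\]

Put $a_c^I=(\sqrt{|I|\sigma_j}\,p_j(c))_{j<s}$ and $b_y^I=(\sqrt{|Z|\sigma_j}\,q_j(y))_{j<s}$. The averages of $\|a_c^I\|^2$ over $I$ and of $\|b_y^I\|^2$ over $Z$ both equal $\sum_{j<s}\sigma_j\le\Gamma$. The average of $(c(y)-\langle a_c^I,b_y^I\rangle)^2$ over $I\times Z$ equals $\sum_{j\ge s}\sigma_j^2$. By Markov's inequality, at least half of the sets $c\in I$ satisfy both the first and the third bound of the lemma.

Start with $I=\Hc$, remove these good sets, and repeat. The process ends after at most $G$ steps. Let $b_y$ be the concatenation of the vectors $b_y^I$ from all steps. Let $a_c$ equal $a_c^I$ in the block of the step at which $c$ was removed, and zero elsewhere.
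\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:finite}]
We use the notation of Algorithm \ref{alg:finite} and analyze one stage, conditionally on the earlier ones.

\emph{Half of the points are treated.} By Lemma \ref{lem:spectral} and Markov's inequality, $|Z_1|\ge3|Z|/4$. On $Z_1$ we have $|r_c(y)|\le1+4\sqrt G\,\Gamma=B$. The average of $\sum_{t\le s}\psi_t(y)^2$ over $Z$ is at most $4e\Delta^2\le B^2/4$. So at most $|Z|/4$ further points are ever dropped, and $|Z_t|\ge|Z|/2$ for all $t$. It follows that there are at most $J$ stages. The definition of $Z_t$ also gives, for every $y$,
\begin{equation}\label{eq:budget}
\sum_{t\le s:\ y\in Z_t}\psi_t(y)^2\le2B^2 .
\end{equation}

\emph{Privacy.} The sets $Z_t$ and weights $w_t$ depend only on earlier draws. If a record $y$ is replaced by $y'$, the law of $\psi_t$ is tilted by
\[u_t(\psi)=\beta\big(\psi(y')1\{y'\in Z_t\}-\psi(y)1\{y\in Z_t\}\big).\]
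By \eqref{eq:budget}, $\sum_tu_t(\psi_t)^2\le8\beta^2B^2=\kappa(\ep',\de')^2$. So the draws are $(\ep',\de')$-DP by Lemma \ref{lem:account}. The statistic $\sum_{y\in Z'}h(y)b_y$ has sensitivity at most $4\sqrt{G\Gamma}$, so $\tilde b$ is also $(\ep',\de')$-DP. Composing at most $2J$ such steps gives $(\ep,\de)$-DP.

\emph{Accuracy.} Let $\eta=1/(2B)$ and $\Phi_t=\sum_{y\in Z}(w_t(y)-h(y)\log w_t(y))$. Then $\Phi_1\le1+n\log N$. Also $\Phi_t\ge-n\log n$, because $w-h\log w\ge h-h\log h$ for $h\ge1$. On $Z_t$ we have $|\eta\psi_t|\le1/2$, so $\log(1+\eta\psi_t)\ge\eta\psi_t-\eta^2\psi_t^2$ and
\[
\Phi_{t+1}-\Phi_t\le-\eta\,\phi_t(\psi_t)+\eta^2\sum_{y\in Z_t}h(y)\psi_t(y)^2 .
\]
Summing over $t$ and using \eqref{eq:budget},
\[
\sum_{t\le s}\phi_t(\psi_t)\le\frac{1+n\log(nN)}{\eta}+2\eta B^2n\le3Bn\log(enN).
\]
By \eqref{eq:gibbs}, the uniformly chosen index $t^*$ therefore satisfies
\[
\E\max_c|\phi_{t^*}(r_c)|\le3B\,\frac ns\log(enN)+\frac{\log(2m)}{\beta}.
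\]
The amount added to $\tilde h(c)$ in this stage is exactly $h(c\cap Z')+\langle a_c,\zeta\rangle-\phi_{t^*}(r_c)$. Since $\|a_c\|^2\le4\Gamma$, the Gaussian maximal inequality gives
\[\E\max_c|\langle a_c,\zeta\rangle|\le KB\sqrt{G\log(2/\de')}/\ep'.\]
This term and $\beta^{-1}\log(2m)$ are both at most $KBGJ\log(eJ/\de)/\ep$. The sets $Z'$ of the different stages partition $Y$. Summing over at most $J$ stages and using $B\le K\sqrt G\,\Delta\log(en)$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rate}]
\emph{Upper bound.} We may assume $d\le n$, since otherwise the bound exceeds $1$. Run the following three mechanisms, each with parameters $(\ep/3,\de/3)$.
\begin{enumerate}
\item Apply Theorem \ref{thm:round} to obtain $\pi$. This changes the counts by at most $Kd^5\ell^2/\ep$, in expected supremum.
\item Apply Lemma \ref{lem:net} to the records $\pi(x_i)$, with $Y=\pi(\X)$ and with $\Hc$ the class of traces of $\C$ on $Y$. By part 1 of Lemma \ref{lem:cells} and Sauer's lemma, $J\le Kd^3\log(en)$ and $G\le Kd^4\log(en)$. So replacing each set by its image under $\rho$ costs at most $Kd^6\ell^3/\ep$. As $d\le n$, we have $\log|\Hc_0|\le Kv\ell$.
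\item Merge the points of $Y$ that $\Hc_0$ does not separate. The dual VC dimension is at most $v$, so at most $(|\Hc_0|+1)^v$ points remain. Apply Proposition \ref{prop:finite} to $\Hc_0$ on these points, with $s=\lfloor\ep n\rfloor$ and $\Delta=2\disc_\C(s)$. This is allowed by part 1 of Lemma \ref{lem:cells}. Now $G\le Kv\ell$, $J\le Kv^2\ell$, $\log(eJ/\de)\le K\ell$ and $n/s\le2/\ep$. The error is at most $Kv^6\ell^6\disc_\C(s)/\ep$.
\end{enumerate}
The composition is $(\ep,\de)$-DP. Estimate $n\Ph_x(c)$ by the value of $\tilde h$ at $\rho$ of the trace of $c$, rounded to the nearest element of $\{0,\dots,n\}$. Rounding at most doubles the error. Then choose $z\in\X^n$ so that $n\Ph_z$ is closest to these estimates in $\|\cdot\|_\C$. The minimum is attained because the distances are integers. Since $x$ is itself a candidate, this at most doubles the error again. Dividing by $n$ gives the upper bound. For $\Rp_n$, add the VC inequality $\E\|\Ph_x-P\|_\C\le K\sqrt{v/n}$ \citep{vdv1996}.

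\emph{Lower bound.} For a nonempty finite $S\subset\X$, let $\gamma(S)$ be the minimum of $\max_c|\sum_{y\in S\cap c}\chi(y)|$ over all $\chi:S\to\{-1,0,1\}$ with at least $|S|/18$ nonzero values. Let $\gamma\ge1$ be the maximum of $\gamma(S)$ over $|S|\le s$. Coloring a set by repeated partial colorings gives
\[\disc_\C(s)\le\gamma(1+18\log s)\le18\gamma\log(en).\]

We claim that there are $p\le s$ pairs of points $(y_i^0,y_i^1)$ such that
\begin{equation}\label{eq:sep}
\max_c\Big|\sum_{i\le p}\big(c(y_i^{\xi_i})-c(y_i^{\xi_i'})\big)\Big|\ge\gamma\quad\text{whenever }\xi,\xi'\in\{0,1\}^p\text{ differ in at least }p/12\text{ places.}
\end{equation}
If $\gamma=1$, take one pair that is separated by a member of $\C$. Otherwise a maximizing set $S$ has at least two points, and we take $p=\lfloor|S|/2\rfloor\ge|S|/3$ disjoint pairs from it. The signed sum in \eqref{eq:sep} is then a partial coloring with at least $p/6\ge|S|/18$ nonzero values. This proves the claim.

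Let $P_\xi$ put mass $\mu$ on each $y_i^{\xi_i}$, and the remaining mass on a fixed point. We choose $\mu$ so that any guess of one bit $\xi_i$ from the output, the other bits being fixed, has average error probability at least $1/6$.
\begin{itemize}
\item For $R_n$, take $\mu=\lfloor1/\ep\rfloor/n$, and let the input be a database with empirical measure $P_\xi$. Flipping one bit changes $\lfloor1/\ep\rfloor$ records. By group privacy the two output laws satisfy the DP inequality with parameters $(1,e\de/\ep)$. So the average error probability is at least $(1-e/10)/(1+e)>1/6$.
\item For $\Rp_n$, take $\mu=1/(3\ep n)$ and draw the input from $P_\xi^n$. Under the natural coupling, flipping one bit changes $1/(3\ep)$ records in expectation. Each change moves the output law by at most $e^\ep-1+\de\le2\ep$ in total variation. So the two laws are within $2/3$ of each other, and the average error probability is at least $1/6$.
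\end{itemize}
In both cases $p\mu\le1$ and $\mu\ge1/(3\ep n)$.

Let $\xi$ be uniform, and let $\hat\xi$ minimize $\|M-P_{\hat\xi}\|_\C$. In expectation $\hat\xi$ is wrong in at least $p/6$ places. So with probability at least $1/12$ it is wrong in at least $p/12$ places. On that event, \eqref{eq:sep} gives
\[\|M-P_\xi\|_\C\ge\tfrac12\|P_{\hat\xi}-P_\xi\|_\C\ge\mu\gamma/2.\]
The risk is thus at least $\gamma/(72\ep n)$, which gives the left side of \eqref{eq:rate}. The bound $\Rp_n\ge K^{-1}n^{-1/2}$ is the classical one for estimating a Bernoulli parameter, applied to two points separated by a member of $\C$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:shatter}]
The upper bound follows from Theorem \ref{thm:rate} and (D2).

For the lower bound, let $\mathbb F$ be the algebraic closure of $\mathbb F_2$, and let $\C$ be the class of affine hyperplanes in $\mathbb F^\nu$. A trace is determined by its affine span, which is spanned by at most $\nu$ of its points. So there are at most $(s+1)^\nu$ traces on $s$ points. For an affine subspace $F$, consider the hyperplanes containing $F$. A point can split this class only if it lies outside $F$, and those hyperplanes that contain the point then contain a subspace of larger dimension. By induction, the Littlestone dimension is finite.

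Let $q$ be a power of $2$ and $S=\mathbb F_q^\nu$. There are at most $2q^\nu$ hyperplanes of $S$, and each is a trace of $\C$. Every point lies on $(q^\nu-1)/(q-1)$ of them, and every pair of points on $(q^{\nu-1}-1)/(q-1)$. So for any $\chi:S\to\{-1,1\}$,
\[
\sum_c\Big(\sum_{y\in c}\chi(y)\Big)^2=q^{\nu-1}|S|+\frac{q^{\nu-1}-1}{q-1}\Big(\sum_{y\in S}\chi(y)\Big)^2\ge q^{2\nu-1},
\]
where $c$ ranges over these hyperplanes. Hence $\disc_\C(q^\nu)\ge q^{(\nu-1)/2}/\sqrt2$. By monotonicity, $\disc_\C(s)=\Omega(s^{1/2-1/(2\nu)})$, and Theorem \ref{thm:rate} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:donsker}]
\begin{enumerate}
\item If $\Ldim\C=\infty$, then for every $N$ there are points $y_1,\dots,y_N$ and sets $c_1,\dots,c_N\in\C$ with $y_i\in c_j$ if and only if $i\le j$ \citep{alon2019}. We use two results of \citet{bun2015}.
\begin{itemize}
\item For $\ep\le1$ and $n'\ge2n$, running an $(\ep,\de)$-DP mechanism on $n$ records drawn with replacement from $n'$ records is $(6\ep n/n',\ 4e^{6\ep n/n'}\de n/n')$-DP.
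\item Suppose that a $(1/5,\,1/(50n'^2))$-DP mechanism on $\{1,\dots,N\}^{n'}$ returns a value between the smallest and the largest record with probability at least $3/4$, on every input. Then $n'=\Omega(\log^*N)$.
\end{itemize}
Suppose that $M$ has population risk at most $1/8$. Given $n'=30n$ records in $\{1,\dots,N\}$, draw $n$ of them with replacement and run $M$ on the corresponding points $y_i$. Return the least $j$ whose estimate for $c_j$ is at least $1/2$, or $N$ if there is none. With probability at least $3/4$ the error of $M$ is below $1/2$, and then $j$ lies between the smallest and the largest record. This mechanism is $(1/5,\de_n)$-DP, and $\de_n\le1/(50n'^2)$ for large $n$. As $N$ is arbitrary, we have a contradiction.
\item By Sauer's lemma, Corollary \ref{cor:shatter} applies with $\nu=v$, and its upper bound is attained by a synthetic database. Since $\ell=n^{o(1)}$, this gives the displayed bound. A VC class on a countable set is $P$-Donsker for every $P$ \citep{vdv1996}. The weak convergence now follows from Slutsky's lemma.\qedhere
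\end{enumerate}
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:band}]
The class $\C'=\{c\cap c':c,c'\in\C\}$ contains $\C$ and has finite Littlestone dimension \citep{alon2020}. So Theorem \ref{thm:donsker} applies to it. Part 1 follows from $|T_\Fam(z)-T_\Fam(x)|\le\|\Ph_z-\Ph_x\|_\C$.

For part 2, we use the central limit theorem under sequences \citep[Section 2.8.3]{vdv1996}. It implies that if $\C$ is a VC class on a countable set and $\|P_n-P\|_{\C'}\to0$, then the empirical process of $n$ draws from $P_n$ converges weakly to $\GG_P$ in $\ell^\infty(\C)$. We have $\|\Ph_z-P\|_{\C'}\to0$ in probability. By passing to almost surely convergent subsequences, we see that the conditional law of $\sqrt n\|\Ph_{z^*}-\Ph_z\|_\C$ converges weakly, in probability, to that of $\|\GG_P\|_\C$. Since $\GG_P$ is not identically zero, the distribution function of $\|\GG_P\|_\C$ is continuous and strictly increasing on $[0,\infty)$ \citep{gaenssler2007}. So $\hat t$ converges as claimed. The coverage statement follows from Theorem \ref{thm:donsker} and Slutsky's lemma.
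\end{proof}

\section{Algorithms}\label{app:alg}

In all three algorithms, any choice that is not explicitly random is made by a fixed rule that does not look at the data.

\subsection{Private rounding}

Here $k=2^{d+1}n$, and $\St_0,\dots,\St_d$ are the strata of $\C$ as a class on $\Xb$. The constants are
\[
T=(d+1)(n+d+1),\qquad\Lambda=(2n+1)^d\big(2^d(k+1)\big)^d,\qquad\beta=\frac{\kappa(\ep,\de/2)}{\sqrt{2(d+1)}},
\]
\[
\lambda=\beta^{-1}\log(40nT\Lambda/\de),\qquad\theta_r=2(d+1-r)\lambda\quad(0\le r\le d+1).
\]

\begin{algorithm}[H]
\caption{Private rounding}\label{alg:round}
\small
INPUT: $x\in\X^n$, $\ep$, $\de$
\begin{algorithmic}[1]
\STATE $Z\leftarrow\X$, partitioned into cells by part 2 of Lemma \ref{lem:cells}
\FOR{epoch $=0,\dots,d$}
\STATE For $y\in Z$, let $\tau(y)$ be the center of the cell containing $y$
\STATE For $g\in\{0,1\}^{\Xb}$, let $E_g=\{y\in Z:g(y)\ne g(\tau(y))\}$. Set $W\leftarrow Z$
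\FOR{level $r=d,d-1,\dots,0$}
\REPEAT
\STATE $f(g)=\#\{i:x_i\in W\cap E_g\}$ and $\Li=\{g\in\St_r:f(g)>\theta_{r+1}\}$. Abort if $|\Li|>\Lambda$
\STATE Draw $\omega\in\Li\cup\{\bot\}$, with weight $e^{\beta f(g)}$ for $g\in\Li$ and weight $e^{\beta(\theta_{r+1}+\lambda)}$ for $\bot$
\STATE If $\omega\ne\bot$, set $W\leftarrow W\setminus E_\omega$
\UNTIL{$\omega=\bot$}
\ENDFOR
\STATE Define $\pi=\tau$ on $W$, and set $Z\leftarrow Z\setminus W$
\STATE Group the points of $Z$ by their cell and by the draw that removed them from $W$
\STATE Partition each group into new cells by part 2 of Lemma \ref{lem:cells}
\ENDFOR
\end{algorithmic}
OUTPUT: $\pi$, or a fixed constant map if the algorithm aborted
\end{algorithm}

\subsection{Private net}

\begin{algorithm}[H]
\caption{Private net}\label{alg:net}
\small
INPUT: histogram $h$ of $n$ records in $Y$, class $\Hc$, $\ep$, $\de$
\begin{algorithmic}[1]
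\STATE $T=nJ$, $\beta=\kappa(\ep,\de)/\sqrt{2J}$, and $w(y)=1/N$ for all $y\in Y$
\FOR{$t=1,\dots,T$}
\STATE $\Li_t=\{c\triangle c':c,c'\in\Hc,\ w(c\triangle c')<1\}$
\STATE Draw $B_t\in\Li_t$ with probability proportional to $e^{\beta h(B_t)}$, and double $w$ on $B_t$
\ENDFOR
\STATE Let $\Hc_0\subset\Hc$ be maximal subject to $w(c\triangle c')\ge1$ for all distinct $c,c'\in\Hc_0$
\STATE For $c\in\Hc$, choose $\rho(c)\in\Hc_0$ with $w(c\triangle\rho(c))<1$
\end{algorithmic}
OUTPUT: $\Hc_0$ and $\rho$
\end{algorithm}

\subsection{Release on a finite space}

Here $\ep'=\ep/(2J)$, $\de'=\de/(2J)$, $B=1+4\sqrt G\,\Gamma$ and $\beta=\kappa(\ep',\de')/(\sqrt8B)$.

\begin{algorithm}[H]
\caption{Private counts on a finite space}\label{alg:finite}
\small
INPUT: histogram $h$ of $n$ records in $Y$, class $\Hc$, $s$, $\Delta$, $\ep$, $\de$
\begin{algorithmic}[1]
\STATE $Z\leftarrow Y$, and $\tilde h(c)\leftarrow0$ for all $c\in\Hc$
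\WHILE{$Z\ne\emptyset$ (each pass is a \emph{stage})}
\STATE Take $a_c,b_y,r_c$ from Lemma \ref{lem:spectral} for $Z$
\STATE $Z_1=\{y\in Z:\|b_y\|^2\le4G\Gamma\}$, and $w_1(y)=1/|Z|$ for $y\in Z$
\FOR{$t=1,\dots,s$}
\STATE $\phi_t(\psi)=\sum_{y\in Z_t}\psi(y)(h(y)-w_t(y))$
\STATE Draw $\psi_t\in\{\pm r_c:c\in\Hc\}$ with probability proportional to $e^{\beta\phi_t(\psi_t)}$
\STATE $w_{t+1}=w_t\cdot(1+\psi_t/(2B))$ on $Z_t$, and $w_{t+1}=w_t$ on $Z\setminus Z_t$
\STATE $Z_{t+1}=\{y\in Z_1:\sum_{j\le t}\psi_j(y)^2\le B^2\}$
\ENDFOR
\STATE Draw $t^*$ uniformly from $\{1,\dots,s\}$, and set $Z'=Z_{t^*}$
\STATE $\tilde b=\sum_{y\in Z'}h(y)b_y+\zeta$, where $\zeta$ has i.i.d.\ $N(0,32G\Gamma\log(2/\de')/\ep'^2)$ coordinates
\STATE Add $\langle a_c,\tilde b\rangle+\sum_{y\in Z'}r_c(y)w_{t^*}(y)$ to $\tilde h(c)$ for each $c$, and set $Z\leftarrow Z\setminus Z'$
\ENDWHILE
\end{algorithmic}
OUTPUT: $\tilde h$
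\end{algorithm}

\end{document}
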